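\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\sing}{\mathrm{s}}
\allowdisplaybreaks

\title[Embedded singular spectrum]{Embedded singular spectrum of maximal dimension for decaying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the embedded singular spectrum of a half-line Schr\"odinger operator with a decaying potential can be. For each $\alpha\in[\frac12,1)$ we construct a potential of size $O(x^{-\alpha})$ with singular continuous spectrum of exact dimension $2(1-\alpha)$, so Remling's upper bound is attained by a spectral measure. We also attain the Christ--Kiselev bounds for weighted $L^p$ potentials. In particular, a potential which lies in $L^p$ for every $p>1$ can have singular continuous spectrum of dimension one. For decay in the mean square, we show that packing dimension decides, up to the endpoint, which singular measures occur.
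\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singular spectrum of the operator
\begin{equation}\label{1.1}
H=-\frac{d^2}{dx^2}+V(x)
\end{equation}
on $L^2(0,\infty)$, with a Dirichlet condition at $0$. Our potentials are real and uniformly locally integrable, so $H$ is self-adjoint and bounded below. Let $u(x,k)$ solve $-u''+Vu=k^2u$ with $u(0,k)=0$, $u'(0,k)=k$. The spectral measure $\rho$ of $H$ is the measure for which the transform
\[
\hat g(k^2)=\int_0^\infty g(x)\,\frac{u(x,k)}{k}\,dx
\]
is unitary from $L^2(0,\infty)$ onto $L^2(\mathbb R,d\rho)$. At positive energies it is convenient to pass to the measure
\[
d\mu(k)=k^{-2}\,d\rho(k^2),\qquad k>0,
\]
which equals $\frac2\pi dk$ when $V=0$. We write $\mu_\sing$ for the singular part of $\mu$.

Let $B(k,\eta)=[k-\eta,k+\eta]$. The Hausdorff dimension and the packing dimension of a measure $\nu$ are the $\nu$-essential suprema of, respectively, the lower and the upper limit of
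\begin{equation}\label{1.2}
\frac{\log\nu(B(k,\eta))}{\log\eta},\qquad \eta\downarrow0.
\end{equation}
Equivalently, they are the smallest Hausdorff and packing dimensions of a set which carries $\nu$; see \cite[Chapter 10]{Falconer}. If \eqref{1.2} converges to $d$ for $\nu$-a.e.\ $k$, we say that $\nu$ has exact dimension $d$.

If $V\in L^1$, then $\mu_\sing=0$. Under slower decay, the absolutely continuous spectrum survives as long as $V\in L^2$ (Christ--Kiselev \cite{CK98}, Remling \cite{Remling98}, Deift--Killip \cite{DK99}), but singular spectrum may be embedded in it. Two theorems limit its size. Remling \cite{Remling00a} proved that for $\frac12<\alpha\le1$,
\begin{equation}\label{1.3}
V(x)=O(x^{-\alpha})\quad\Longrightarrow\quad \dim_{\mathrm H}\mu_\sing\le2(1-\alpha).
\end{equation}
Christ--Kiselev \cite{CK01} proved that for $1<p\le2$, $p'=p/(p-1)$ and $0<\gamma p'\le1$,
\begin{equation}\label{1.4}
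(1+x)^\gamma V\in L^p\quad\Longrightarrow\quad \dim_{\mathrm H}\mu_\sing\le1-\gamma p'.
\end{equation}
Our main result is that \eqref{1.3} cannot be improved.

\begin{thm}\label{T1.1}
Let $\frac12\le\alpha<1$. There is a smooth potential $V$ with the following properties:
\begin{enumerate}[(i)]
\item (pointwise decay) $V(x)=O(x^{-\alpha}(\log x)^{-N})$ as $x\to\infty$, for every $N$;
\item (embedded spectrum) $H\ge0$ and $d\mu=\frac2\pi dk+d\nu$, where $\nu$ is a singular continuous probability measure on $[1,2]$ of exact dimension $2(1-\alpha)$.
\end{enumerate}
\end{thm}

The bound \eqref{1.3} is proved by estimating the set of energies at which solutions fail to have WKB asymptotics. Remling \cite{Remling00b} and Kriecherbauer--Remling \cite{KR01} showed that this set can have dimension $2(1-\alpha)$. A large exceptional set, however, need not carry any spectral measure, and even the existence of embedded singular continuous spectrum was for some time an open problem. It was settled by Denisov \cite{Denisov03} for $L^2$ potentials (see also Killip--Simon \cite{KS09}) and by Kiselev \cite{Kiselev05} for potentials with $\lvert V(x)\rvert\le h(x)/(1+x)$, where $h\to\infty$ arbitrarily slowly. For slowly growing $h$, the dimension is zero by \eqref{1.3}.

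The work closest to ours is that of Denisov--Kupin \cite{DK05}. They used inverse spectral theory to show that the dimension bound is sharp when decay is measured by weighted $L^2$ norms, which covers the case $p=2$ of \eqref{1.4}. To our knowledge, it has remained open whether a spectral measure can attain \eqref{1.3}, or \eqref{1.4} with $p<2$. We refer to \cite{DKsurvey} for a survey of the area.

The two questions call for opposite behavior. At a given $L^2$ norm, pointwise decay requires the potential to be spread evenly, whereas a small $L^p$ norm with $p<2$ requires it to concentrate on a sparse set. Theorem~\ref{T1.1} is proved with a random Cantor measure. An arithmetic Cantor measure answers the second question.

\begin{thm}\label{T1.2}
Let $0<d\le1$. There is a smooth potential $V$ such that
\begin{equation}\label{1.5}
(1+x)^{(1-d)/p'}V\in L^p(0,\infty)\qquad\text{for all }p\in(1,\infty],
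\end{equation}
$H\ge0$, and $d\mu=\frac2\pi dk+d\nu$, where $\nu$ is a singular continuous probability measure on $[1,2]$ of exact dimension $d$.
\end{thm}

For $d=1$, this is a potential in $\bigcap_{p>1}L^p$ with singular continuous spectrum of full dimension. Together, the two theorems give the exact answer in the weighted Lebesgue spaces.

\begin{cor}\label{C1.3}
For $1<p\le\infty$ and $\gamma\ge0$, let
\[
d(p,\gamma)=\begin{cases}1-\gamma p', & 1<p\le2,\\ 2(1-\gamma-1/p), & 2\le p\le\infty,\end{cases}
\]
and assume $0<d(p,\gamma)\le1$. Then the maximum of $\dim_{\mathrm H}\mu_\sing$ over all potentials with $(1+x)^\gamma V\in L^p$ equals $d(p,\gamma)$.
\end{cor}

Our method has a parallel in Lukic's work \cite{Lukic14} on potentials which are superpositions of decaying oscillations. There, the Pr\"ufer amplitude is expanded over tuples of frequencies, each weighted by a product of first order small divisors. Oscillating terms are removed by repeated integration by parts, and the small divisors are summed without any Diophantine condition. We use an expansion of a similar form for the inverse problem: the frequencies are the points of a prescribed singular spectrum, and the quantity being expanded is the potential.

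To state the expansion, let $\nu$ be a probability measure with compact support in $(0,\infty)$, and let $\tilde\nu$ be the even probability measure on $\mathbb R$ which equals $\nu/2$ on $(0,\infty)$. Let $K_x$ be the operator on $L^2(\tilde\nu)$ with kernel
\begin{equation}\label{1.6}
K_x(k,k')=\frac{\sin(k-k')x}{k-k'}=\frac12\int_{-x}^xe^{i(k-k')y}\,dy.
\end{equation}
Then $K_x\ge0$, and we can define
\begin{equation}\label{1.7}
A_s(x)=\bigl\langle(I+K_x)^{-1}k^se^{ikx},\,e^{-ikx}\bigr\rangle_{L^2(\tilde\nu)},\qquad s=0,1.
\end{equation}
Inner products are linear in the first argument. We will see that the potential with $d\mu=\frac2\pi dk+d\nu$ is bounded by $2\lvert A_0\rvert+2\lvert A_1\rvert$. Throughout the paper, $L=\lceil\log x\rceil$.

\begin{lemma}\label{L1.4}
There are absolute constants $x_0,C_0$ with the following property. Let $x\ge x_0$, and assume:
\begin{enumerate}[(i)]
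\item (scales) the numbers $\delta,\ell$ obey
\begin{equation}\label{1.8}
L/x\le\delta\le L^{-4}\ell,\qquad \ell\le1;
\end{equation}
\item (clusters) $\tilde\nu=\sum_j\lambda_j(\,\cdot-c_j)$ is a finite sum of translates of positive measures $\lambda_j$ on $[-\delta,\delta]$;
\item (separation) $c_j\in[-2,2]$, and $\lvert c_i-c_j\rvert\ge\ell$ for $i\ne j$.
\end{enumerate}
Put $a=C_0L^2\delta$. Then there are absolutely convergent expansions
\begin{equation}\label{1.9}
A_0(x)=\sum g_0\,e^{ix\Phi},\qquad A_1(x)=\sum(c_{j_0}g_0+g_1)\,e^{ix\Phi}.
\end{equation}
The sums run over $J\ge0$, chains $(j_0,\dots,j_J)$ with $j_{q-1}\ne j_q$, and signs $\sigma\in\{\pm1\}^J$, and
\begin{equation}\label{1.10}
\Phi=2c_{j_0}+\sum_{q=1}^J(\sigma_q-1)\Delta_q,\qquad \Delta_q=c_{j_{q-1}}-c_{j_q}.
\end{equation}
The coefficients $g_0,g_1$ depend only on $x$, $\sigma$, the measures $\lambda_{j_0},\dots,\lambda_{j_J}$ and the differences $\Delta_1,\dots,\Delta_J$. They extend holomorphically to complex $\Delta_q$ with $\lvert\Delta_q\rvert>\ell/4$, and there they obey
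\begin{equation}\label{1.11}
\lvert g_s\rvert\le a\prod_{q=1}^J\frac a{\lvert\Delta_q\rvert}.
\end{equation}
\end{lemma}

\begin{remark}
The bound \eqref{1.11} alone gives $\lvert V\rvert\le CMa$ for $M$ clusters, which leads only to dimension $1-\alpha$. The gain in both theorems comes from \eqref{1.10}: $\Phi/2$ is an integer combination of the $c_j$ whose coefficients add up to $1$. Every term therefore oscillates, to all orders. A similar count of coefficients is used in \cite{Lukic14} to explain which resonances occur on the unit circle.
\end{remark}

Finally, one can ask which singular measures occur at a given rate of decay. For decay in the mean square, the answer is governed by packing dimension.

\begin{thm}\label{T1.5}
Let $0<d<1$, and consider potentials $V\in L^2(0,\infty)$ with
\begin{equation}\label{1.12}
\int_x^\infty V(y)^2\,dy=O(x^{d-1}).
\end{equation}
\begin{enumerate}[(i)]
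\item For every such potential, $\mu_\sing$ has packing dimension at most $d$.
\item If $\nu$ is a singular probability measure with compact support in $(0,\infty)$ and packing dimension less than $d$, then there is such a potential for which $\mu_\sing$ and $\nu$ are mutually absolutely continuous.
\end{enumerate}
\end{thm}

\begin{remark}
By part (i), the bound \eqref{1.3} also holds for packing dimension when $\frac12<\alpha<1$. A measure of Hausdorff dimension zero and packing dimension one is thus never the singular part for a potential which is $O(x^{-\alpha})$ with $\alpha>\frac12$. Part (ii) is in the spirit of \cite{DK05}. We do not know whether it remains true with \eqref{1.12} replaced by the pointwise bound $V(x)=O(x^{d/2-1})$.
\end{remark}

Section~\ref{S2} collects what we need from inverse spectral theory, and Section~\ref{S3} proves Lemma~\ref{L1.4}. Theorem~\ref{T1.1} is proved in Section~\ref{S4}, Theorem~\ref{T1.2} and Corollary~\ref{C1.3} in Section~\ref{S5}, and Theorem~\ref{T1.5} in Section~\ref{S6}.

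\section{Preliminaries}\label{S2}

Let $\nu$ be a probability measure with compact support in $(0,\infty)$, and let $v_y(k)=\sin ky$. We use the following case of the Gelfand--Levitan theorem \cite{GL55,Levitan87}. The equation
\begin{equation}\label{2.1}
\mathcal L(x,y)+\langle v_x,v_y\rangle+\int_0^x\mathcal L(x,t)\langle v_t,v_y\rangle\,dt=0,\qquad 0\le y\le x,
\end{equation}
with inner products in $L^2(\nu)$, has a unique solution. The potential $V_\nu(x)=2\frac d{dx}\mathcal L(x,x)$ is smooth, and the measure $\rho$ with $\rho((-\infty,0])=0$ and $d\mu=\frac2\pi dk+d\nu$ is a spectral measure for it. The next lemma shows that $V_\nu$ is bounded, so it is limit point at infinity and its spectral measure is unique.

Together with \eqref{1.7}, we use the quantities
\[
P_s(x)=\bigl\lVert(I+K_x)^{-1/2}k^se^{ikx}\bigr\rVert^2_{L^2(\tilde\nu)},\qquad s=0,1.
\]
The identities below belong to the theory of Krein systems (see \cite{Denisov06}); we include their short derivation.

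\begin{lemma}\label{L2.1}
The functions $V_\nu$ and $V_\nu'$ are bounded, and
\begin{equation}\label{2.2}
\lvert V_\nu\rvert\le2\lvert A_0\rvert+2\lvert A_1\rvert,\qquad P_s'=-\lvert A_s\rvert^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=(I+K_x)^{-1}$, $e=e^{ikx}$, and $(f\otimes f)h=\langle h,f\rangle f$. The operator $K_x$ commutes with the reflection $k\mapsto-k$ and with complex conjugation. In particular, $A_0$ is real and $\langle Z\bar e,\bar e\rangle=P_0$. On odd functions, $K_x=\int_0^xv_y\otimes v_y\,dy$, so \eqref{2.1} is solved by $\mathcal L(x,y)=-\langle Zv_x,v_y\rangle$. Since $\langle Zv_x,v_x\rangle=\frac12(P_0-A_0)$, we obtain $V_\nu=A_0'-P_0'$.

By \eqref{1.6},
\[
\partial_xK_x=\tfrac12(e\otimes e+\bar e\otimes\bar e),\qquad i(kK_x-K_xk)=\tfrac12(e\otimes e-\bar e\otimes\bar e).
\]
Also, $\partial_xZ=-Z(\partial_xK_x)Z$ and $Zk-kZ=Z(kK_x-K_xk)Z$. With $f=k^se$, these give
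\[
P_s'=i\langle(Zk-kZ)f,f\rangle-\langle Z(\partial_xK_x)Zf,f\rangle=-\lvert\langle Zf,\bar e\rangle\rvert^2=-\lvert A_s\rvert^2.
\]
The bilinear form $\int(Zf)h\,d\tilde\nu$ is symmetric, and $A_0$ is its value at $f=h=e$. Differentiating, $A_0'=2iA_1-P_0A_0$. Therefore
\[
V_\nu=2iA_1-P_0A_0+A_0^2.
\]
Since $\lvert A_0\rvert\le P_0\le1$, this proves \eqref{2.2}. Finally, $\lVert Z\rVert\le1$, $\lVert\partial_xZ\rVert\le1$, and $k$ is bounded on $\supp\tilde\nu$, so $A_s$, $P_0$ and their derivatives are bounded.
\end{proof}

We will have to estimate $(I+K_x)^{-1/2}$ on functions which oscillate at the edge of the band $[-x,x]$. This reduces to a problem of rational approximation.

\begin{lemma}\label{L2.2}
Let $\lambda$ be a compactly supported positive measure of mass at most $1$, and let $D$ be the operator on $L^2(\lambda)$ with kernel \eqref{1.6}. Let $x\ge3$ and $\delta\ge L/x$. Let $F$ be a rational function which vanishes at $\infty$ and has no poles in $\{\Im t\le\delta\}$, and denote $\lVert F\rVert_\delta^2=\int_{\mathbb R}\lvert F(t+i\delta)\rvert^2dt$. Then for all $g\in L^2(\lambda)$,
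\begin{equation}\label{2.3}
\bigl\lVert(I+D)^{-1/2}(ge^{itx})\bigr\rVert\le2\lVert F\rVert_\delta+\lVert g-F\rVert_{L^2(\lambda)}.
\end{equation}
\end{lemma}

\begin{proof}
Define $T:L^2(-x,x)\to L^2(\lambda)$ by $(Tf)(t)=\int_{-x}^xf(y)e^{ity}dy$. Then $D=\frac12TT^*$, so $\lVert(I+D)^{-1/2}T\rVert\le\sqrt2$. By the Paley--Wiener theorem,
\[
F(t)=\int_0^\infty f(y)e^{-ity}\,dy,\qquad \int_0^\infty e^{2\delta y}\lvert f(y)\rvert^2dy=\frac1{2\pi}\lVert F\rVert_\delta^2.
\]
The part of $e^{itx}F(t)$ coming from $y\le2x$ is $T$ applied to $f(x-\cdot)$, and it contributes at most $\lVert F\rVert_\delta$. By Cauchy--Schwarz, the part coming from $y>2x$ is bounded pointwise by $\delta^{-1/2}e^{-2\delta x}\lVert F\rVert_\delta\le\lVert F\rVert_\delta$. On this part and on $(g-F)e^{itx}$, use $\lVert(I+D)^{-1/2}\rVert\le1$.
\end{proof}

Our approximants will be built from the Blaschke factor of the half-plane $\{\Im t<\delta\}$,
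\begin{equation}\label{2.4}
w(t)=\frac t{t-2i\delta}.
\end{equation}
It obeys $\lvert w\rvert\le1$ for $\Im t\le\delta$, and $\lvert w\rvert\le\frac12$ on $[-\delta,\delta]$.

\section{Proof of Lemma~\ref{L1.4}}\label{S3}

The assumptions of Lemma~\ref{L1.4} are in force in this section, $C$ denotes absolute constants, and $x_0$ is taken as large as needed. Let $D_j$ be the operator on $L^2(\lambda_j)$ with kernel \eqref{1.6}, and let
\[
S_j=(I+D_j)^{-1/2},\qquad R=4L\delta.
\]
The first step is an estimate for one cluster, uniform in the measure $\lambda_j$.

\begin{lemma}\label{L3.1}
If $g$ is holomorphic and $\lvert g\rvert\le1$ on the disk $\lvert t\rvert\le R$, then
\begin{equation}\label{3.1}
\lVert S_j(ge^{\pm itx})\rVert\le CL\sqrt\delta.
\end{equation}
\end{lemma}

\begin{proof}
Since $S_j$ commutes with complex conjugation, it suffices to treat the plus sign. We use the Hermite interpolant
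\[
F(t)=\frac1{2\pi i}\oint_{\lvert\zeta\rvert=R}\frac{g(\zeta)}{\zeta-t}\left(1-\frac{w(t)^L}{w(\zeta)^L}\right)d\zeta.
\]
On the contour, $\lvert w(\zeta)\rvert^{-1}\le1+\frac1{2L}$, so $\lvert w(\zeta)\rvert^{-q}\le2$ for $0\le q\le L$. By Cauchy's formula, on $[-\delta,\delta]$ we have
\[
\lvert g-F\rvert\le4\cdot2^{-L}\le4x^{-1/2}\le4\sqrt\delta.
\]
Factoring $w(\zeta)^L-w(t)^L$ gives
\[
F(t)=-\frac{\delta}{\pi(t-2i\delta)}\sum_{q=0}^{L-1}w(t)^q\oint_{\lvert\zeta\rvert=R}\frac{g(\zeta)\,w(\zeta)^{-q-1}}{\zeta-2i\delta}\,d\zeta.
\]
Thus $F$ is rational, its only pole is $2i\delta$, and $\lvert F(t)\rvert\le8L\delta/\lvert t-2i\delta\rvert$ for $\Im t\le\delta$. Hence $\lVert F\rVert_\delta\le CL\sqrt\delta$, and \eqref{2.3} implies \eqref{3.1}.
\end{proof}

The interaction of two clusters costs one small divisor. For $\sigma=\pm1$ and complex $\Delta$ with $\lvert\Delta\rvert>\ell/4$, let $W^\sigma_{ij}(\Delta):L^2(\lambda_j)\to L^2(\lambda_i)$ be the operator with kernel
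\[
\frac{\sigma}{2i}\,\frac{e^{i\sigma(t-t')x}}{\Delta+t-t'},
\]
and let $B_{ij}^\sigma(\Delta)=S_iW_{ij}^\sigma(\Delta)S_j$. This operator is holomorphic in $\Delta$.

\begin{lemma}\label{L3.2}
We have $\lVert B^\sigma_{ij}(\Delta)\rVert\le CL^2\delta/\lvert\Delta\rvert$.
\end{lemma}

\begin{proof}
By \eqref{1.8}, $4R\le\ell/8$. Therefore $(\Delta+t-t')^{-1}$ is holomorphic and bounded by $2/\lvert\Delta\rvert$ for $\lvert t\rvert,\lvert t'\rvert\le2R$. The coefficient of $(t/R)^p(t'/R)^q$ in its Taylor series is at most $2^{1-p-q}/\lvert\Delta\rvert$ in absolute value. Each monomial gives a rank one operator, whose norm after multiplication by $S_i$ and $S_j$ is at most $CL^2\delta$ by Lemma~\ref{L3.1}. It remains to sum in $p$ and $q$.
\end{proof}

Choose $C_0$ so that $a=C_0L^2\delta$ dominates both the square of the right-hand side of \eqref{3.1} and the numerator in Lemma~\ref{L3.2}. The small divisors are then summable because of separation alone. Indeed, if $Y\subset[-4,4]$ and the points of $Y\cup\{0\}$ are $\ell$-separated, with $0\notin Y$, then by \eqref{1.8},
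\begin{equation}\label{3.2}
\sum_{y\in Y}\frac a{\lvert y\rvert}\le\frac{2a}\ell\Bigl(1+\log\frac4\ell\Bigr)\le\frac CL\le\frac18.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L1.4}]
Identify $L^2(\tilde\nu)$ with $\bigoplus_jL^2(\lambda_j)$ by writing $k=c_j+t$. The diagonal blocks of $K_x$ are the $D_j$. For $i\ne j$, its $(i,j)$ block is $\sum_{\sigma=\pm1}e^{i\sigma\Delta x}W^\sigma_{ij}(\Delta)$ with $\Delta=c_i-c_j$. Hence, with $S=\bigoplus_jS_j$,
\[
(I+K_x)^{-1}=S(I+B)^{-1}S,\qquad B_{ij}=\sum_{\sigma=\pm1}e^{i\sigma(c_i-c_j)x}B_{ij}^\sigma(c_i-c_j),
\]
and $B_{jj}=0$. By Lemma~\ref{L3.2}, \eqref{3.2} and the Schur test, $\lVert B\rVert\le\frac14$, so $(I+B)^{-1}=\sum_J(-B)^J$.

In terms of the bilinear pairing $(f,h)=\int fh$, for which $Z=(I+K_x)^{-1}$ and $S$ are symmetric, $A_s=(Sk^se^{ikx},(I+B)^{-1}Se^{ikx})$. The $j$-th component of $k^se^{ikx}$ is $e^{ic_jx}(c_j+t)^se^{itx}$. Multiplying out the blocks gives \eqref{1.9}, with
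\[
g_s=(-1)^J\Bigl(S_{j_0}t^se^{itx},\ B^{\sigma_1}_{j_0j_1}(\Delta_1)\dotsm B^{\sigma_J}_{j_{J-1}j_J}(\Delta_J)\,S_{j_J}e^{itx}\Bigr)
\]
and $\Phi=c_{j_0}+c_{j_J}+\sum_q\sigma_q\Delta_q$. This agrees with \eqref{1.10}, because $c_{j_J}=c_{j_0}-\sum_q\Delta_q$. The coefficients have the stated dependence on the parameters. Since $R\le1$, Lemmas~\ref{L3.1} and \ref{L3.2} give \eqref{1.11}, and absolute convergence follows from \eqref{3.2}.
\end{proof}

\section{Proof of Theorem~\ref{T1.1}}\label{S4}

We first describe a family of Cantor measures, which will be used in the next section as well. Fix $d\in(0,1]$ and a large integer $n_0$. For $n\ge n_0$, let
\begin{equation}\label{4.1}
\ell_n=2^{-n^2},\qquad M_n=2^{\lfloor dn^2-n^{3/2}\rfloor},\qquad X_n=1/\ell_{n+1}.
\end{equation}
Let $b_{n_0}=M_{n_0}$, $b_{n+1}=M_{n+1}/M_n$ and $\delta_n=2b_{n+1}\ell_{n+1}$. Then
\[
\log_2b_{n+1}=2dn-\tfrac32\sqrt n+O(1),\qquad \log_2\frac{\ell_n}{\delta_n}=2(1-d)n+\tfrac32\sqrt n+O(1).
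\]
For $x\in[X_n,X_{n+1}]$, we have $L=O(n^2)$ and $x\delta_n\ge2b_{n+1}$. We can therefore fix $n_0$ so large that $X_{n_0}\ge x_0$, all $b_n$ are integers with $b_n\ge2$,
\begin{equation}\label{4.2}
\sum_{q>n}b_q\ell_q\le\delta_n\le\frac{\ell_n}{10},\qquad \sum_{q\ge n_0}b_q\ell_q\le\frac12,
\end{equation}
and \eqref{1.8} holds with $\delta=\delta_n$, $\ell=\ell_n$ for all $x\in[X_n,X_{n+1}]$. With this choice of scales, the number $a$ from Lemma~\ref{L1.4} obeys
\begin{equation}\label{4.3}
aL\le C\ell_n.
\end{equation}

The digits at level $n$ are the $b_n$ numbers
\[
\kappa_n\in\{-b_n+1,\,-b_n+3,\,\dots,\,b_n-1\}.
\]
To each word $(\kappa_{n_0},\dots,\kappa_n)$, attach an offset $\xi_{\kappa_{n_0}\dots\kappa_n}\in[-\frac12,\frac12]$. Given the offsets, let $\nu$ be the distribution of
\begin{equation}\label{4.4}
\frac32+\sum_{q\ge n_0}\ell_q\bigl(\kappa_q+\xi_{\kappa_{n_0}\dots\kappa_q}\bigr),
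\end{equation}
where the digits are independent and uniformly distributed. By \eqref{4.2}, $\supp\nu\subset[1,2]$.

Fixing the digits up to level $n$ splits $\nu$ into $M_n$ clusters of mass $1/M_n$. Each lies within $\delta_n$ of its center $c_j$, which is the partial sum of \eqref{4.4} over $q\le n$. As the last offset in that partial sum varies, $c_j$ ranges over an interval $I_j$ of length $\ell_n$. These intervals obey
\begin{equation}\label{4.5}
\dist(I_i,I_j)\ge\ell_n,\qquad i\ne j.
\end{equation}
Indeed, this is clear if the two words differ only at level $n$. If they first differ at a level $q<n$, the distance is at least $\ell_q-2\delta_q\ge\ell_n$. We index the reflected clusters of $\tilde\nu$ by negative integers, so that $c_{-j}=-c_j$ and $I_{-j}=-I_j$. Then \eqref{4.5} holds for all indices, and Lemma~\ref{L1.4} applies to $\tilde\nu$ for every $x\in[X_n,X_{n+1}]$.

\begin{lemma}\label{L4.1}
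For every choice of offsets, $\nu$ is singular continuous and has exact dimension $d$.
\end{lemma}

\begin{proof}
The support of $\nu$ has Lebesgue measure at most $2M_n\delta_n\le M_n\ell_n\to0$. Let $k\in\supp\nu$ and $\ell_{n+1}\le\eta<\ell_n$. The interval $B(k,\eta)$ contains a cluster of level $n+1$ and meets at most four clusters of level $n$. Thus $1/M_{n+1}\le\nu(B(k,\eta))\le4/M_n$. By \eqref{4.1}, the quotient \eqref{1.2} converges to $d$. In particular, there are no atoms.
\end{proof}

For the rest of this section, the offsets are independent random variables, as in the constructions of Salem sets \cite{Salem51,Bluhm96}. Their common density $\phi$ is the infinite convolution of the uniform densities on the centered intervals of lengths $1/(2q^2)$, $q\ge1$. It is smooth and supported in $[-\frac12,\frac12]$. Placing one derivative on each of the first $q$ factors shows that
\begin{equation}\label{4.6}
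\lVert\phi^{(q)}\rVert_1\le4^q(q!)^2\le(4q^2)^q.
\end{equation}

\begin{lemma}\label{L4.2}
There is an absolute constant $C$ such that, for $n\ge n_0$ and $x\in[X_n,X_{n+1}]$,
\[
\mathbb P\Bigl(\lvert V_\nu(x)\rvert>C\ell_n\sqrt{M_n}\Bigr)\le8e^{-2L^2}.
\]
\end{lemma}

\begin{proof}
Write $M=M_n$ and $\ell=\ell_n$, and condition on all offsets except those of level $n$. The measures $\lambda_j$ and the intervals $I_j$ are then fixed. The centers $c_1,\dots,c_M$ are independent, and the density $\phi_j$ of $c_j$ is a copy of $\phi$ rescaled to $I_j$.

Let $h$ denote the coefficient of $e^{ix\Phi}$ in one of the two series \eqref{1.9}, and let $d_{ij}=\dist(I_i,I_j)$. Allow each $c_j$ to be complex and within $\ell/4$ of $I_j$, keeping $c_{-j}=-c_j$. Then $\lvert\Delta_q\rvert\ge\frac12d_{j_{q-1}j_q}$ and $\lvert c_{j_0}\rvert\le3$. By Lemma~\ref{L1.4}, $h$ is holomorphic on this region, and for each chain $\mathbf j=(j_0,\dots,j_J)$,
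\begin{equation}\label{4.7}
\sum_\sigma\sup\lvert h\rvert\le\Omega(\mathbf j):=4a\prod_{q=1}^J\frac{4a}{d_{j_{q-1}j_q}}.
\end{equation}
By \eqref{3.2} and \eqref{4.5}, $\sum_{i\ne j}4a/d_{ij}\le\frac12$ for every $j$. Summing outward from a fixed entry of the chain, we get
\begin{equation}\label{4.8}
\sum_{\mathbf j}\Omega(\mathbf j)\le16Ma,\qquad \sum_{\mathbf j\ni j}\Omega(\mathbf j)\le4a\sum_{J\ge0}(J+1)2^{-J}=16a.
\end{equation}

We first estimate the mean. By \eqref{1.10}, $\Phi/2$ is an integer combination of centers with coefficient sum $1$. Substituting $c_{-j}=-c_j$ does not change the parity of that sum, so $\Phi=2\sum_{j>0}N_jc_j$ with integers $N_j$ whose sum is odd. Pick $j$ with $N_j\ne0$, and integrate by parts $L$ times in $c_j$. By \eqref{4.6}, Cauchy's estimates on disks of radius $\ell/4$, and the Leibniz rule,
\[
\left\lvert\int\phi_j\,h\,e^{ix\Phi}\,dc_j\right\rvert\le\frac1{(2x)^L}\left(\frac{4L^2}\ell+\frac{4L}\ell\right)^L\sup\lvert h\rvert\le\frac1x\sup\lvert h\rvert.
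\]
The last step uses $x\ell\ge L^5$, which follows from \eqref{1.8}. Since $M\le1/\ell\le x$, summing with \eqref{4.7} and \eqref{4.8} gives
\begin{equation}\label{4.9}
\lvert\mathbb EA_s(x)\rvert\le16a.
\end{equation}

We next estimate the fluctuations. Moving one center $c_j$ within $I_j$ affects only the chains which contain $j$ or $-j$. By \eqref{4.8}, it changes $A_s(x)$ by at most $64a$. McDiarmid's inequality \cite{McDiarmid89} states that a real function of $M$ independent variables, which changes by at most $\beta$ when any one of them is changed, deviates from its mean by $\tau$ or more with probability at most $2\exp(-2\tau^2/(M\beta^2))$. Apply it to the real and imaginary parts of $A_0$ and $A_1$, with $\tau=64aL\sqrt M$. By \eqref{4.9}, outside an event of probability $8e^{-2L^2}$,
\[
\lvert A_s(x)\rvert\le16a+128aL\sqrt M,\qquad s=0,1.
\]
These bounds do not depend on the offsets on which we conditioned. The lemma follows from \eqref{2.2} and \eqref{4.3}.
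\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Take $d=2(1-\alpha)$ and $V=V_\nu$. Property (ii) holds by Lemma~\ref{L4.1}. For $x\in[X_n,X_{n+1}]$, we have $\log_2x=n^2+O(n)$, so
\[
\ell_n\sqrt{M_n}\le2^{-\alpha n^2-n^{3/2}/2}\le Cx^{-\alpha}\exp\bigl(-c(\log x)^{3/4}\bigr)
\]
with $c>0$. The probabilities in Lemma~\ref{L4.2} are summable along the sequence $x=\sqrt i$, $i\in\mathbb N$. By the Borel--Cantelli lemma, almost surely (i) holds along this sequence. Its spacing is $O(1/x)$, and $V'$ is bounded by Lemma~\ref{L2.1}. Since $\alpha<1$, it follows that (i) holds for all $x$.
\end{proof}

\section{Proofs of Theorem~\ref{T1.2} and Corollary~\ref{C1.3}}\label{S5}

We use the measure from Section~\ref{S4} with all offsets equal to zero. The sets of digits are symmetric, so the centers of level $n$ of $\tilde\nu$ are the points
\begin{equation}\label{5.1}
c=\tfrac32\epsilon+\sum_{q=n_0}^n\ell_q\kappa_q,\qquad \epsilon=\pm1,
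\end{equation}
and all the measures $\lambda_j$ coincide. We regard $\epsilon$ as one more digit. Define
\[
G_q(x)=\min\Bigl(b_q,\ \frac1{\lvert\sin2\ell_qx\rvert}\Bigr),\qquad \mathcal D_n(x)=\prod_{q=n_0}^nG_q(x).
\]
The potential turns out to be dominated pointwise by this product of majorants of Dirichlet kernels.

\begin{lemma}\label{L5.1}
For $n\ge n_0$ and $x\in[X_n,X_{n+1}]$, we have $\lvert V_\nu(x)\rvert\le C\ell_n\mathcal D_n(x)$.
\end{lemma}

\begin{proof}
To each step of a chain in \eqref{1.9}, assign the difference of the digit vectors of its two endpoints. A difference vector $z$ has even entries, with $\lvert z_q\rvert\le2b_q$, and it determines the corresponding $\Delta=\Delta(z)\in[-4,4]$. Distinct difference vectors give values of $\Delta$ at least $\ell_n$ apart. Indeed, by \eqref{4.2}, the distance is at least $1$ if they differ in the entry for $\epsilon$, and at least $2\ell_q-4\delta_q\ge\ell_q$ if they first differ at level $q$. By \eqref{3.2},
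\begin{equation}\label{5.2}
\sum_{z\ne0}\frac a{\lvert\Delta(z)\rvert}\le\frac18.
\end{equation}

Group the terms of \eqref{1.9} according to $J$, $\sigma$ and the difference vectors $z^{(1)},\dots,z^{(J)}$. Since the $\lambda_j$ coincide, $g_0$, $g_1$ and $\Phi-2c_{j_0}$ are constant within a group. It remains to sum $e^{2ixc}$ or $ce^{2ixc}$ over the possible initial centers $c=c_{j_0}$.

An initial digit vector is possible exactly when subtracting each partial sum $z^{(1)}+\dots+z^{(i)}$ from it leaves an admissible digit vector. This is a separate condition on each digit. At level $q$, it restricts $\kappa_q$ to an intersection of translates of the set of digits, which is a possibly empty progression $\mathcal P_q$ of step $2$ with at most $b_q$ terms. The possible initial vectors thus form a product set. By the formula for a geometric sum and by summation by parts,
\[
\Bigl\lvert\sum_{\kappa\in\mathcal P_q}e^{2ix\ell_q\kappa}\Bigr\rvert\le G_q(x),\qquad \Bigl\lvert\sum_{\kappa\in\mathcal P_q}\ell_q\kappa\,e^{2ix\ell_q\kappa}\Bigr\rvert\le3b_q\ell_qG_q(x).
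\]
By \eqref{5.1} and \eqref{4.2}, the sums of $e^{2ixc}$ and $ce^{2ixc}$ over the group are both at most $C\mathcal D_n(x)$ in absolute value. Summing over groups with \eqref{1.11} and \eqref{5.2},
\[
\lvert A_s(x)\rvert\le Ca\,\mathcal D_n(x)\sum_{J\ge0}2^J8^{-J}.
\]
Now use \eqref{2.2} and \eqref{4.3}.
\end{proof}

\begin{lemma}\label{L5.2}
The function $\mathcal D_n$ is bounded by $M_n$, has period $T_n=\pi/(2\ell_n)$, and its mean over a period is at most $2^{O(n\log n)}$.
\end{lemma}

\begin{proof}
The first two claims are immediate, since $T_n/T_{n-1}$ is an integer. Let $n>n_0$. The function $1/G_n=\max(1/b_n,\lvert\sin2\ell_nx\rvert)$ has Lipschitz constant $2\ell_n$. On an interval of length $T_{n-1}$, it therefore varies by at most $\pi\ell_n/\ell_{n-1}$, which is at most $1/b_n$ by \eqref{4.2}. Hence $\sup G_n\le2\inf G_n$ on any such interval. Splitting a period of $\mathcal D_n$ into periods of $\mathcal D_{n-1}$, we obtain
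\[
\operatorname{mean}(\mathcal D_n)\le2\operatorname{mean}(\mathcal D_{n-1})\operatorname{mean}(G_n).
\]
Since $\operatorname{mean}(G_n)\le C\log b_n\le Cn$, induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Let $V=V_\nu$. In view of Lemma~\ref{L4.1}, only \eqref{1.5} needs proof. Let $1<p<\infty$ and $\gamma=(1-d)/p'$. Since $T_n\le X_{n+1}$, Lemmas~\ref{L5.1} and \ref{L5.2} give
\[
\int_{X_n}^{X_{n+1}}(1+x)^{\gamma p}\lvert V(x)\rvert^p\,dx\le X_{n+1}^{1+\gamma p}\,\ell_n^p\,M_n^{p-1}\,2^{O(n\log n)}.
\]
By \eqref{4.1}, the base $2$ logarithm of the right-hand side is at most
\[
\bigl(1+\gamma p-p+(p-1)d\bigr)n^2-(p-1)n^{3/2}+O(n\log n).
\]
The coefficient of $n^2$ vanishes, so these integrals are summable in $n$. For $p=\infty$, note that on $[X_n,X_{n+1}]$,
\[
x^{1-d}\lvert V(x)\rvert\le CX_{n+1}^{1-d}\ell_nM_n\le2^{-n^{3/2}+O(n)}.\qedhere
\]
\end{proof}

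\begin{proof}[Proof of Corollary~\ref{C1.3}]
Let $d=d(p,\gamma)$. The upper bound is trivial if $d=1$. If $d<1$ and $p\le2$, it is \eqref{1.4}. If $d<1$ and $p>2$, H\"older's inequality gives $(1+x)^{\gamma'}V\in L^2$ for every $\gamma'<\gamma+\frac1p-\frac12$, and the bound follows from \eqref{1.4} with exponent $2$.

For $p\le2$, the value $d$ is attained by Theorem~\ref{T1.2}. For $p\ge2$, it is attained by Theorem~\ref{T1.1} with $\alpha=\gamma+1/p$, because then $x^\gamma V(x)=O(x^{-1/p}(\log x)^{-2})$.
\end{proof}

\section{Proof of Theorem~\ref{T1.5}}\label{S6}

For part (i), we bound the size of $u(x,k)$ on the singular spectrum. The argument is a local form of the sum rule method of \cite{DK99,KS03}. Its analog in Szeg\H o's theory is the estimate of orthonormal polynomials against the singular part of the measure; compare also \cite{DK05}.

\begin{lemma}\label{L6.1}
Assume \eqref{1.12}, and let $\chi\in C_0^\infty(0,\infty)$ with $\chi\ge0$ and $\int\chi=1$. Then for $N\ge1$,
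\begin{equation}\label{6.1}
\int\chi(k)\int_0^Nu(x,k)^2\,dx\,d\mu_\sing(k)\le CN^d.
\end{equation}
\end{lemma}

\begin{proof}
Constants may depend on $\chi$ and $V$. We consider complex $k$ with $\Re k\in\supp\chi$ and $\tau=\Im k\in[0,1]$. If $\Psi$ is holomorphic in the first quadrant and continuous up to the positive real axis, then Stokes' theorem, applied with a third order almost analytic extension of $\chi$, gives
\begin{equation}\label{6.2}
\Bigl\lvert\int\chi\Psi\,dk\Bigr\rvert\le C\int_0^1\tau^3\sup_{\supp\chi}\lvert\Psi(\cdot+i\tau)\rvert\,d\tau.
\end{equation}

Let $U=u'-iku$, $m_-=u'/u$ and $r_-=(u'+iku)/U$. For $x,\tau>0$, we have $\Im m_-<0$, so $\lvert1-r_-\rvert=2\lvert k\rvert/\lvert m_--ik\rvert\le C$. A direct calculation gives
\[
r_-'=2ikr_--\frac V{2ik}(1-r_-)^2,\qquad r_-(0)=1.
\]
By Duhamel's formula,
\begin{equation}\label{6.3}
\lvert r_-(x,k)\rvert\le e^{-2\tau x}+C\int_0^xe^{-2\tau(x-y)}\lvert V(y)\rvert\,dy.
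\end{equation}
Define
\[
\mathcal V(x)=(1+x)^{-3}+\int_0^x(1+x-y)^{-3}\lvert V(y)\rvert\,dy.
\]
By \eqref{6.2} and \eqref{6.3}, $\lvert\int\chi r_-\,dk\rvert\le C\mathcal V(x)$. For real $k$, we have $\partial_x\log\lvert U\rvert=\frac V{2k}\Im r_-$. Applying the last bound with $\chi/k$ in place of $\chi$, we get, for $1\le x<X$,
\begin{equation}\label{6.4}
\int\chi\log\frac{\lvert U(x,k)\rvert^2}{\lvert U(X,k)\rvert^2}\,dk\ge-C\int_x^\infty\lvert V\rvert\mathcal V\,dy.
\end{equation}

Next, let $f$ be the solution for the potential $V1_{[0,X]}$ which equals $e^{iky}$ for $y\ge X$. At the point $x$, let $m_+=f'/f$ and $r_+=(m_+-ik)/(m_++ik)$. For $\tau>0$, we have $\Im m_+>0$, so $\lvert r_+\rvert\le C$. Moreover,
\[
\Im(f'\bar f)(x)=\Im(k^2)\int_x^\infty\lvert f\rvert^2\,dy\ge c\tau\bigl(\lvert f(x)\rvert^2+\lvert f'(x)\rvert^2\bigr),
\]
since $V$ is uniformly locally integrable. The same argument applies to $u$ on $[x-1,x]$. Thus $\pm\Im m_\pm\ge c\tau(1+\lvert m_\pm\rvert^2)$, and
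\begin{equation}\label{6.5}
\frac1{1-r_-r_+}=\frac{(m_--ik)(m_++ik)}{2ik(m_--m_+)}=O(1/\tau),
\end{equation}
uniformly in $x$ and $X$. For real $k$, we have $\lvert r_-\rvert=1$, $\Im(f'\bar f)=k$ and $\lvert u'f-uf'\rvert=\lvert U(X,k)\rvert$. It follows that $\lvert r_+\rvert<1$ and
\[
\Re\frac{1+r_-r_+}{1-r_-r_+}=\frac{1-\lvert r_+\rvert^2}{\lvert1-r_-r_+\rvert^2}=\frac{\lvert U(x,k)\rvert^2}{\lvert U(X,k)\rvert^2}.
\]
Apply \eqref{6.2} to $\Psi=2r_-r_+/(1-r_-r_+)$, which is $O(\lvert r_-\rvert/\tau)$ by \eqref{6.5}. With \eqref{6.3}, this gives
\begin{equation}\label{6.6}
\int\chi\,\frac{\lvert U(x,k)\rvert^2}{\lvert U(X,k)\rvert^2}\,dk\le1+C\mathcal V(x).
\end{equation}

The measure $\mu$ for the potential $V1_{[0,X]}$ is $\frac2\pi k^2\lvert U(X,k)\rvert^{-2}dk$, and it converges vaguely to the measure $\mu$ for $V$ as $X\to\infty$ \cite{Carmona83}. The measures $\lvert U(x,k)/U(X,k)\rvert^2dk$ therefore converge to
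\[
d\varsigma=\tfrac\pi2k^{-2}\lvert U(x,k)\rvert^2\,d\mu.
\]
The functional $\varsigma\mapsto\int\chi\log\varsigma'\,dk$, where $\varsigma'$ is the density of the absolutely continuous part, is upper semicontinuous under this convergence \cite[Section 5]{KS03}. By \eqref{6.4} and Jensen's inequality,
\[
\int\chi\varsigma'\,dk\ge1-C\int_x^\infty\lvert V\rvert\mathcal V\,dy,
\]
while $\int\chi\,d\varsigma\le1+C\mathcal V(x)$ by \eqref{6.6}. Subtracting, and using $k^2u^2\le\lvert U\rvert^2$,
\begin{equation}\label{6.7}
\int\chi(k)\,u(x,k)^2\,d\mu_\sing(k)\le C\mathcal V(x)+C\int_x^\infty\lvert V\rvert\mathcal V\,dy.
\end{equation}
Splitting $V$ at $x/2$ and using Young's inequality shows that $\mathcal V$ also obeys \eqref{1.12}. The last term in \eqref{6.7} is thus $O(x^{d-1})$, and $\int_1^N\mathcal V=O(N^{d/2})$. Integrating \eqref{6.7} over $[1,N]$ proves \eqref{6.1}, since the contribution of $[0,1]$ is bounded.
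\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.5}(i)]
Fix $\varepsilon\in(0,1)$. By Lemma~\ref{L6.1} and the Borel--Cantelli lemma along powers of $2$, for $\mu_\sing$-a.e.\ $k_0$ we have
\begin{equation}\label{6.8}
\int_0^{N+1}u(x,k_0)^2\,dx\le N^{d+\varepsilon}\qquad\text{for all large }N.
\end{equation}
Fix such a $k_0\in\supp\mu$. Choose $\beta>0$ with $H+\beta\ge0$, and let $\omega=\sqrt{E+\beta}$ and $\omega_0=\sqrt{k_0^2+\beta}$. Let $\psi$ be an even Schwartz function with $\psi(0)=1$ whose Fourier transform is supported in $[-1,1]$, and put
\[
\Psi_N(E)=\psi(N(\omega-\omega_0))+\psi(N(\omega+\omega_0)).
\]
This is a superposition of the functions $\cos t\omega$ with $0\le t\le N$. Take $f\in L^2(0,1)$ with $\hat f(k_0^2)\ne0$. By finite propagation speed, $g=\Psi_N(H)f$ is supported in $[0,N+1]$. The continuous functions $\hat g$ and $\Psi_N\hat f$ agree $\rho$-a.e., hence at $k_0^2$. By Cauchy--Schwarz, \eqref{6.8} and the rapid decay of $\psi$, for large $N$,
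\[
c\le\lvert\hat g(k_0^2)\rvert^2\le CN^{d+\varepsilon}\int\lvert\Psi_N\hat f\rvert^2\,d\rho\le CN^{d+\varepsilon}\Bigl(\mu\bigl(B(k_0,N^{\varepsilon-1})\bigr)+N^{-2}\Bigr).
\]
The upper limit of \eqref{1.2} for $\mu$ at $k_0$ is therefore at most $(d+\varepsilon)/(1-\varepsilon)$. For $\mu_\sing$-a.e.\ $k_0$, the ratio $\mu_\sing(B(k_0,\eta))/\mu(B(k_0,\eta))$ tends to $1$, so the same bound holds for $\mu_\sing$. Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.5}(ii)]
Choose $d'$ strictly between the packing dimension of $\nu$ and $d$. The increasing sets
\[
Y_i=\{k\in\supp\nu\mid\nu(B(k,\eta))\ge\eta^{d'}\text{ for all }\eta\le1/i\}
\]
exhaust $\nu$-almost all points. Let $\nu_1$ be the probability measure proportional to $\sum_ii^{-2}\nu|_{Y_i}$. It is equivalent to $\nu$, and $\nu_1(\mathbb R\setminus Y_i)\le C/i$. We show that $V=V_{\nu_1}$ obeys \eqref{1.12}. By \eqref{2.2},
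\[
\int_x^\infty V^2\,dy\le8\bigl(P_0(x)+P_1(x)\bigr),
\]
where $P_s$ now refers to $\nu_1$. It suffices to estimate $P_s(x)$ for large $x$.

Let $\delta=L/x$ and $i=\lfloor1/\delta\rfloor$. Let $t_1,\dots,t_N$ be a maximal $\delta$-separated subset of $Y_i\cup(-Y_i)$. The definition of $Y_i$ implies $N\le C\delta^{-d'}$, so
\[
\theta:=LN\delta\le CL^2x^{d'-1}\le1.
\]
With $w$ from \eqref{2.4}, define
\[
\mathcal B(t)=\prod_{l=1}^Nw(t-t_l)^L,\qquad F_s(t)=t^s(1-\mathcal B(t))^2.
\]
On $Y_i\cup(-Y_i)$ we have $\lvert\mathcal B\rvert\le2^{-L}$, and on $\mathbb R$ we have $\lvert\mathcal B\rvert\le1$. Hence
\[
\lVert t^s-F_s\rVert^2_{L^2(\tilde\nu_1)}\le C(4^{-L}+1/i)\le C\delta.
\]

For Blaschke products $\mathcal B_1,\mathcal B_2$ of the half-plane $\{\Im t<\delta\}$ which equal $1$ at infinity, the two terms of $1-\mathcal B_1\mathcal B_2=(1-\mathcal B_1)+\mathcal B_1(1-\mathcal B_2)$ are orthogonal on the boundary line. Since $\lVert1-w\rVert_\delta^2=4\pi\delta$, it follows that $\lVert1-\mathcal B\rVert_\delta^2=4\pi\theta$. Outside a fixed bounded interval, we also have $\lvert1-\mathcal B(t+i\delta)\rvert\le4\theta/\lvert t\rvert$. These two bounds give $\lVert F_s\rVert_\delta^2\le C\theta$ for $s=0,1$. By Lemma~\ref{L2.2},
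\[
P_s(x)\le C(\theta+\delta)=O(x^{d-1}).
\]
Thus $V$ obeys \eqref{1.12}, and its singular part is $\mu_\sing=\nu_1$.
\end{proof}

\end{document}
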